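\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\E}{\mathbf{E}}
\newcommand{\pr}{\mathbf{Pr}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\Po}{\mathbf{Po}}
\newcommand{\Bin}{\mathbf{Bin}}
\newcommand{\e}{\epsilon}
\newcommand{\whp}{w.h.p.}

\title{Regular subhypergraphs and the $k$-core threshold\\ of a random hypergraph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, apart from a narrow window and finitely many cases, the pairs $(r,k)$ for which a random $r$-uniform hypergraph acquires a $k$-regular subhypergraph at the same density as a $k$-core. The two thresholds are equal if $k\ge e^{(1+\e)\sqrt r}$ and different if $k\le e^{(1-\e)\sqrt r}$. For large $k$ and $r=k^{o(1)}$, the critical average degree is the larger of the $k$-core threshold and $k+(1+o(1))\sqrt{rk/\log k}$.
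\end{abstract}

We study the density at which a sparse random hypergraph first contains a regular subhypergraph. Fix integers $r,k\ge2$. Let $H_r(n,c)$ be a uniformly random $r$-uniform hypergraph with $n$ vertices and $\lfloor cn/r\rfloor$ edges, so that $c$ is the average degree. A \emph{$k$-regular subhypergraph} is a non-empty set of edges in which every vertex has degree $0$ or $k$. It must lie inside the $k$-core, the largest subhypergraph of minimum degree at least $k$. For $(r,k)\ne(2,2)$ the threshold for a non-empty $k$-core is
\begin{equation}\label{eck}
c_{r,k}=\inf_{\mu>0}\frac{\mu}{\pr(\Po(\mu)\ge k-1)^{r-1}},
\end{equation}
by Pittel, Spencer and Wormald~\cite{PSW} for graphs and by Molloy~\cite{Mol} and Kim~\cite{Kim} in general.

\medskip
{\bf Question:} For which $r$ and $k$ does a $k$-regular subhypergraph appear at $c_{r,k}$?
\medskip

For graphs, two opposite answers have been proposed. Bollob\'as, Kim and Verstra\"ete~\cite{BKV} showed that there is a gap between the two thresholds when $k=3$, and conjectured a gap for every $k\ge4$. Pretti and Weigt~\cite{PW} predicted from the cavity method that there is none for $k\ge4$. Letzter~\cite{Let} proved that the property has a sharp threshold, and Gao~\cite{Gao} that for large $k$ the first $k$-regular subgraph fills most of the core. Upper bounds were obtained from the $(k+2)$-core by Pra\l{}at, Verstra\"ete and Wormald~\cite{PVW}, and from the $(k+1)$-core by Chan and Molloy~\cite{CM} and Anastos~\cite{Ana}. Mitsche, Molloy and Pra\l{}at~\cite{MMP}, whose paper is our starting point, brought the upper bound down to $c_{2,k}+e^{-k/300}$ for large $k$.

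These upper bounds use the factor theory of graphs, which has no counterpart for $r\ge3$. Exact factors in random hypergraphs of bounded degree have been studied when all degrees are equal~\cite{CFMR,FP}, and Devlin and Kahn~\cite{DK} found fractional perfect matchings in an irregular model. We know of no earlier result that locates the threshold for a regular subhypergraph when $r\ge3$.

We show that each of the two proposed behaviours occurs, and we find the boundary between them.

\begin{theorem}\label{mt1}
For every $\e\in(0,1)$, the following hold for all $r,k\ge2$ with $r+k$ sufficiently large.
\begin{enumerate}
\item[(a)] If $\log k\ge(1+\e)\sqrt r$, then for every $c>c_{r,k}$, $H_r(n,c)$ \whp\footnote{That is, with probability $1-o(1)$ as $n\to\infty$ with $r,k,c$ fixed. All logarithms are natural.} has a $k$-regular subhypergraph.
\item[(b)] If $\log k\le(1-\e)\sqrt r$, then for some $c>c_{r,k}$, $H_r(n,c)$ \whp\ has no $k$-regular subhypergraph.
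\end{enumerate}
\end{theorem}

So for every fixed $r$ the two thresholds are exactly equal once $k$ is large. The proof includes $r=2$, where this conclusion contradicts the conjecture of~\cite{BKV}. The change of behaviour comes from a second obstruction, which we locate asymptotically.

\begin{theorem}\label{mt2}
For every $\e\in(0,1)$ there are $\delta>0$ and $k_0$ such that the following hold when $k\ge k_0$ and $2\le r\le k^{\delta}$.
\begin{enumerate}
\item[(a)] If $c>\max\{c_{r,k},\,k+(1+\e)\sqrt{rk/\log k}\}$, then $H_r(n,c)$ \whp\ has a $k$-regular subhypergraph.
\item[(b)] If $c<\max\{c_{r,k},\,k+(1-\e)\sqrt{rk/\log k}\}$, then \whp\ it has none.
\end{enumerate}
\end{theorem}

Here is the reason for the second term. At average degree $k+x$, the edges left out of a $k$-regular subhypergraph must cover a vertex $v$ about $d(v)-k$ times. This number has mean $x$ and standard deviation about $\sqrt k$. So the omitted edges must favour vertices of large degree in each of their $r$ positions. Only a proportion $\exp(-rk/2x^2)$ of all edges are biased enough, and we need a proportion $x/k=k^{-1/2+o(1)}$. This forces $x\gtrsim\sqrt{rk/\log k}$. That bound overtakes $c_{r,k}-k\approx\sqrt{k\log k}$ when $r\approx(\log k)^2$.

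There are two difficulties in proving that nothing else gets in the way. First, deleting an edge at a vertex of degree $k$ starts a cascade of further deletions, whose expected size is unbounded as $c\downarrow c_{r,k}$. This is why the stripping procedure of~\cite{MMP} needs a gap. We never let a cascade be forced on us. Each troublesome vertex chooses which of its edges to lose, and avoids the twenty that start the longest cascades. The cascades that remain have moments bounded uniformly in $c$.

Second, we must meet every degree requirement exactly, without Tutte's theorem. We set aside two random sets of edges. Linear programming on one of them cancels the irregularities in expectation. This makes a second moment argument on the other one sharp.

We do not settle the question for small $r+k$ or for $\log k=(1+o(1))\sqrt r$. When the two thresholds differ, we do not determine the larger one exactly.

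\emph{Organization of the paper:} Section~\ref{sfac} states the lemma that replaces Tutte's condition, and Section~\ref{sprel} collects probabilistic tools. Section~\ref{sfind} constructs the subhypergraph. Section~\ref{slow} proves the lower bounds and deduces Theorem~\ref{mt1}. Two longer proofs are deferred to Sections~\ref{score} and~\ref{sabs}.

\section{A substitute for Tutte's condition}\label{sfac}

Given degrees $d(v)$ whose sum is divisible by $r$, place $d(v)$ \emph{points} at each vertex $v$. A \emph{configuration} is a partition of the points into sets of size $r$, called edges. For a set $F$ of edges, $d_F(v)$ is the number of points of $v$ in edges of $F$, and $F$ is an \emph{$f$-factor} if $d_F=f$. For a real function $y$ on the vertices, $y(e)$ is the sum of $y$ over the $r$ points of $e$.

\begin{definition}
In a configuration of minimum degree at least $k$, the \emph{excess} of $v$ is $b(v)=d(v)-k$. As in~\cite{MMP}, $v$ is \emph{low} if $b(v)=0$ and \emph{high} otherwise. Join two edges if they share a low vertex. The components of this relation are the \emph{clusters}.
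\end{definition}

An edge with no low vertex is a cluster by itself. Deleting a cluster takes every low vertex in it to degree $0$, so we have the following.

\begin{observation}\label{obs}
Suppose there is a high vertex, and that $F$ is a union of clusters with $d_F(v)=b(v)$ for every high $v$. Then the edges outside $F$ form a $k$-regular subhypergraph.
\end{observation}

We will build most of $F$ by hand and complete it with the next lemma, which is proved in Section~\ref{sabs}.

\begin{lemma}\label{labs}
There is an absolute constant $C$ with the following property. Fix $r\ge2$ and reals $d_1,d_2$ with $r^C\le d_2\le d_1/r^C$. Let $R_1,R_2$ be independent uniformly random configurations, with prescribed degrees, on a common vertex set $U$. Let $f:U\to\mathbb Z$, and suppose that:
\begin{itemize}
\item[(F1)] $d_i/2\le d_{R_i}(v)\le2d_i$ for all $v\in U$ and $i=1,2$;
\item[(F2)] $\bigl|f(v)-\frac12(d_{R_1}(v)+d_{R_2}(v))\bigr|\le d_2/(320r)$ for all $v\in U$;
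\item[(F3)] $r$ divides $\sum_vf(v)$.
\end{itemize}
Then $R_1\cup R_2$ contains an $f$-factor with probability tending to $1$ as $|U|\to\infty$, uniformly in the degrees and in $f$.
\end{lemma}

\section{Probabilistic preliminaries}\label{sprel}

Constants in $O(\cdot)$ are absolute unless we say otherwise. The symbol $o(\cdot)$ refers to $n\to\infty$, and $o_k(\cdot)$ to $k\to\infty$, uniformly over the values of $r$ and $c$ under discussion. We write $\pi_j(\mu)=\pr(\Po(\mu)=j)$ and $\psi_j(\mu)=\pr(\Po(\mu)\ge j)$. Since $\log(1+t)\ge t-t^2/2$ for $t\ge0$, Stirling's formula gives
\begin{equation}\label{epois}
\pi_j(\mu)\ge\frac1{3\sqrt j}\exp\left(-\frac{(\mu-j)^2}{2j}\right)\qquad\text{for }\mu\ge j\ge1.
\end{equation}

If $X$ is binomial or Poisson with mean $\lambda$, then Chernoff's bounds (see~\cite{JLR}) state that
\[
\pr(X\le\lambda-t)\le e^{-t^2/2\lambda},\qquad
\pr(X\ge\lambda+t)\le e^{-t^2/(2\lambda+2t/3)},\qquad
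\pr(X\ge t)\le(e\lambda/t)^t .
\]
The last bound also applies to $M$ dependent trials, each with conditional success probability at most $\lambda/M$.

We use three standard facts about cores and configurations.

\begin{itemize}
\item[(S1)] (\cite{Mol,Kim,CW}; see also~\cite{GM}.) Let $c>c_{r,k}$, and let $\mu$ be the largest solution of $c=\mu/\psi_{k-1}(\mu)^{r-1}$. For each $j\ge k$, the $k$-core of $H_r(n,c)$ \whp\ has $\pi_j(\mu)n+o(n)$ vertices of degree $j$. Given its degree sequence, the core is uniformly random. Its degrees are at most those of $H_r(n,c)$, so their maximum is \whp\ at most $\log n$, and their empirical moments converge in probability.
\item[(S2)] (\cite{BG}.) A uniform configuration on such a degree sequence is a simple hypergraph with probability bounded away from $0$. So it suffices to prove \whp\ statements for the configuration.
\item[(S3)] In this configuration, the empirical distribution of the neighbourhoods of any fixed depth converges in probability to that of a branching process. In that process each new point belongs to a new vertex, whose degree is distributed as $1+\Po(\mu)$ conditioned to be at least $k$. The same holds when the edges carry independent random labels.
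\end{itemize}

In the branching process, a new vertex is low with probability $q=\pi_{k-1}(\mu)/\psi_{k-1}(\mu)$.

\begin{lemma}\label{lmu}
Let $k$ be large and $2\le r\le k^{0.6}$.
\begin{enumerate}
\item[(a)] If $c>c_{r,k}$ and $x=\mu-k$, then $(r-1)(k-1)q<1$, $x\ge(1-o_k(1))\sqrt{k\log k}$, and $0\le c-\mu\le2\mu/x$.
\item[(b)] $(1-o_k(1))\sqrt{k\log k}\le c_{r,k}-k\le(1+o_k(1))\sqrt{k\log(kr^2)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g(\mu)=(r-1)(k-1)q=(r-1)\mu\pi_{k-2}/\psi_{k-1}$. The logarithmic derivative of $\mu/\psi_{k-1}^{r-1}$ is $(1-g)/\mu$. Also $g$ is strictly decreasing, because $1/q$ is a power series in $\mu$ with positive coefficients. Hence $g<1$ at the largest solution.

By~\eqref{epois} we have $g(k)>1$, so $\mu>k$. Now $\pi_{k-1}(\mu)<1/(k-1)$, and~\eqref{epois} gives the bound on $x$. Comparison with a geometric series gives $1-\psi_{k-1}\le\pi_{k-2}\mu/x$. Thus $(r-1)(1-\psi_{k-1})/\psi_{k-1}\le1/x$, and $c/\mu\le e^{1/x}$. This proves (a), and also the lower bound in (b).

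For the upper bound, evaluate~\eqref{eck} at the $\mu>k$ with $(\mu-k)^2/2\mu=\log(r\sqrt k)$. There $1-\psi_{k-1}\le1/(r\sqrt k)$, so $c_{r,k}\le\mu+O(\sqrt k)$.
\end{proof}

\section{Finding the subhypergraph}\label{sfind}

In this section we prove Theorem~\ref{mt2}(a). Choose $\eta$ small in terms of $\e$, then $\delta$ small in terms of $\eta$, and then $k$ large. The property is increasing, so we may assume $c\le k+k^{1/2+\delta}$. By Lemma~\ref{lmu}, $x=\mu-k$ is $(1-o_k(1))(c-k)$, and
\begin{equation}\label{ex}
(1-o_k(1))\sqrt{k\log k}\le x\le k^{1/2+\delta},\qquad \frac{rk}{x^2}\le\Bigl(1-\frac\e2\Bigr)\log k .
\end{equation}
Set
\[
\alpha=\eta^2/8,\qquad d_1=\eta x,\qquad d_2=d_1k^{-\alpha/2},\qquad \Delta=xk^{-\alpha},\qquad s=\lceil k^{1/4}\rceil .
\]
Let $\Lambda$ be a uniform configuration on a degree sequence as in (S1). We look for a set $F$ as in Observation~\ref{obs}.

\subsection{A first approximation}

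Call a high vertex $v$ \emph{typical} if $|b(v)-x|\le\eta x$, \emph{huge} if $b(v)>k^{0.6}$, and \emph{atypical} otherwise. An edge is typical if all its points are at typical vertices. Let $b^*$ be the excess of a new vertex in the branching process. By Chernoff's bounds and~\eqref{ex},
\begin{equation}\label{etyp}
\pr(|b^*-x|>\eta x)\le k^{-\eta^2/3},\qquad \E(b^*-x)^2\le(1+o_k(1))k .
\end{equation}

For typical $v$ put
\[
\lambda(v)=\frac{b(v)-(d_1+d_2)/2}{d(v)},
\]
and let $\bar\lambda$ be the mean of $\lambda$ for a new vertex conditioned to be typical. Independently for each typical edge $e$, put $e$ into $R_1$ with probability $d_1/k$, or into $R_2$ with probability $d_2/k$. If it is put in neither, \emph{mark} it with probability
\[
\min\Bigl\{1,\ \bar\lambda^{1-r}\prod_{u\in e}\lambda(u)\Bigr\}.
\]
The marked edges will account for most of the excess of the typical vertices.

Each atypical vertex $v$ \emph{offers} its first $2b(v)+2s$ points. An offered point is \emph{usable} if the other $r-1$ points of its edge are at typical vertices.

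\begin{definition}
A high vertex $v$ is \emph{bad} if one of the following holds:
\begin{itemize}
\item[(B1)] $v$ is huge;
\item[(B2)] $v$ is atypical and has fewer than $b(v)+s$ usable points;
\item[(B3)] $v$ is typical, and its numbers of points in $R_1$, in $R_2$, in marked edges, and in edges containing an offered point are not all within $\Delta$ of $d_1$, $d_2$, $b(v)-(d_1+d_2)/2$ and $0$, respectively.
\end{itemize}
\end{definition}

\begin{lemma}\label{lbad}
W.h.p.\ there are at most $e^{-k^{0.1}}n$ bad vertices.
\end{lemma}

\begin{proof}
By (S3) it suffices to bound the probability that the root $v$ of the branching process is bad. Chernoff's bound gives probability $\exp(-\Omega(k^{0.2}))$ for (B1). An offered point fails to be usable with probability at most $rk^{-\eta^2/3}=o_k(1)$, so (B2) has probability at most $e^{-s}$.

Now let $v$ be typical. The four counts in (B3) are binomial. We show that their means are within $o_k(\Delta)$ of the stated values. Each deviation then has probability $\exp(-\Omega(\Delta^2/x))\le\exp(-k^{0.4})$, and the lemma follows.

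For the first two counts, note that $d(v)/k=1+O(k^{-0.4})$ and that an edge at $v$ is typical with probability $1-o_k(k^{-\alpha})$. For the last count, \eqref{etyp} and the Cauchy--Schwarz inequality show that a new point is offered with probability at most
\[
\frac2k\,\E\bigl[(b^*+s)\mathbf 1_{|b^*-x|>\eta x}\bigr]=O\Bigl(\frac xk\,k^{-\eta^2/6}\Bigr).
\]
So its mean is $O(rxk^{-\eta^2/6})=o_k(\Delta)$.

It remains to consider marked edges. A typical edge at $v$ which is not in $R_1\cup R_2$ is marked with probability $\E\min\{1,W\}$. Here $W=\lambda(v)Y_1\cdots Y_{r-1}$, and the $Y_i$ are independent copies of $Y=\lambda/\bar\lambda$. We have $\E Y=1$ and $|Y-1|\le4\eta$. On typical vertices $\lambda$ is a $(1/k)$-Lipschitz function of $b$, and $\bar\lambda=(1+O(\eta))x/k$. So~\eqref{etyp} gives $\Var\,Y\le(1+O(\eta))k/x^2$. By Taylor's theorem,
\[
\E Y^{1+\eta}\le\exp\Bigl((1+O(\eta))\frac{\eta k}{2x^2}\Bigr).
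\]
Since $\lambda(v)\le2k^{-1/2+\delta}$, it follows from~\eqref{ex} that
\[
\frac{\E W^{1+\eta}}{\lambda(v)}\le2k^{-\eta(1/2-\delta)+(1+O(\eta))(1-\e/2)\eta/2}\le k^{-\eta^2}.
\]
Now $W-W^{1+\eta}\le\min\{1,W\}\le W$ and $\E W=\lambda(v)$. Hence the expected number of marked edges at $v$ is $(1-o_k(k^{-\alpha}))\,d(v)\lambda(v)$, as required.
\end{proof}

This is the only place where the second term in Theorem~\ref{mt2}(a) is needed.

\subsection{$k$-core properties}

For a point $p$, let $\ell(p)$ be the number of low vertices in its cluster. Order the points of each high vertex by increasing $\ell(p)$, breaking ties by a fixed rule. All but the last $20$ are the \emph{candidates} of that vertex.

\begin{definition}
Let $X$ be a set of high vertices. A candidate $p$ of $v\in X$ is \emph{$X$-clean} if no high vertex has two points in the cluster of $p$, and no high vertex of that cluster other than $v$ lies in $X$ or in the cluster of another candidate of a vertex of $X$.
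\end{definition}

Call a low vertex \emph{isolated} if the other points of its $k$ edges lie at $k(r-1)$ distinct high vertices.

\begin{lemma}\label{lcore}
W.h.p.\ $\Lambda$ has the following properties.
\begin{enumerate}
\item[(a)] For all $\sigma>0$, any $\sigma n$ vertices have at most $k^{O(1)}\sigma^{7/8}n$ points. If they are high, then the clusters of their candidates contain at most $k^{O(1)}\sigma^{7/8}n$ points in total.
\item[(b)] In every non-empty set $X$ of at most $3e^{-k^{0.1}}n$ high vertices, fewer than $s|X|/4$ candidates fail to be $X$-clean.
\item[(c)] At least $e^{-k^{3\delta}}n$ low vertices are isolated.
\end{enumerate}
\end{lemma}

None of these bounds depends on $c-c_{r,k}$. The proof is in Section~\ref{score}.

\subsection{The selection procedure}

The following procedure builds a set $F$, initially empty. Every choice is made by a fixed rule from the information exposed so far.

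\medskip
\noindent{\bf SELECT}
\begin{enumerate}
\item Expose the set of points in $R_1$, the set of points in $R_2$, and all other edges with their marks. This determines the bad vertices. Let $B$ be the set of them.
\item Expose all edges meeting $B$. If a high vertex outside $B$ has at least $s$ points in these edges, add it to $B$ and repeat this step.
\item Order $B$ as $v_1,v_2,\ldots$ so that $v_i$ has fewer than $s/4$ candidates that are not $\{v_1,\ldots,v_i\}$-clean. For $i=1,2,\ldots$ in turn, add to $F$ the clusters of $b(v_i)-d_F(v_i)$ of the $\{v_1,\ldots,v_i\}$-clean candidates of $v_i$.
\item Add to $F$ the clusters of at most $r-1$ isolated low vertices, so that the number of vertices of $\Lambda$ that are not low vertices of $F$ becomes divisible by $r$. These clusters must share no vertex with each other, with $B$, or with the clusters of Step 3.
\item For each atypical $v\notin B$, add to $F$ the edges of $b(v)-d_F(v)$ usable points of $v$, using only edges that avoid $B$.
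\item Add to $F$ all marked edges that avoid $B$.
\end{enumerate}

\begin{lemma}\label{lsel}
W.h.p.\ every step of SELECT can be carried out. Moreover, $|B|\le3e^{-k^{0.1}}n$, and after Step 4 we have $d_F(v)=b(v)$ for $v\in B$ and $d_F(v)\le1$ for every other high vertex.
\end{lemma}

\begin{proof}
Assume the conclusions of Lemmas~\ref{lbad} and~\ref{lcore}, and put $n_0=\lceil e^{-k^{0.1}}n\rceil$. Suppose that $|B|$ reaches $2n_0$ in Step 2. At that moment at least $n_0$ vertices have been added. Each of them has at least $s-20$ candidates whose edge contains another vertex of $B$. These candidates are not $B$-clean, contrary to Lemma~\ref{lcore}(b). So $|B|<2n_0$.

By Lemma~\ref{lcore}(b), every non-empty $X\subseteq B$ has a vertex with fewer than $s/4$ candidates that are not $X$-clean. So we can construct the order in Step 3 from the last vertex to the first.

A cluster chosen by $v_i$ contains $v_i$ exactly once and no earlier vertex of $B$. Its other high vertices lie in no other cluster chosen by $v_1,\ldots,v_i$. Hence the chosen clusters are distinct, and each high vertex has at most one point in clusters chosen by other vertices. So $d_F(v_i)\le1\le b(v_i)$ when the turn of $v_i$ comes. It has at least $b(v_i)+k-20-s/4\ge b(v_i)$ clean candidates, and $d_F(v_i)$ does not change afterwards.

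Let $Y$ consist of $B$ and the vertices of the clusters chosen in Step 3. Applying Lemma~\ref{lcore}(a) twice shows that $Y$ has at most $e^{-k^{0.1}/2}n$ points. So at most $re^{-k^{0.1}/2}n$ low vertices lie in an edge meeting $Y$. By Lemma~\ref{lcore}(c), linearly many isolated low vertices remain. The maximum degree is at most $\log n$, so we can greedily pick $r-1$ of them with disjoint clusters. Each one adds exactly one low vertex to $F$, so Step 4 is possible.

Finally, an atypical $v\notin B$ has at least $b(v)+s$ usable points, and fewer than $s$ of them lie in edges meeting $B$. The edges of the others are not yet in $F$ and contain no other atypical vertex. So Step 5 is possible.
\end{proof}

\subsection{Completing the factor}

{\bf Proof of Theorem~\ref{mt2}(a).}
Let $U$ be the set of typical vertices outside $B$, so that $|U|\ge n/2$. After SELECT, $F$ is a union of clusters, and $d_F(v)=b(v)$ for every high $v\notin U$. Put $f(v)=b(v)-d_F(v)$ for $v\in U$. Let $R_i'$ consist of the edges of $R_i$ that avoid $B$. None of them is in $F$, and each is a cluster.

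The probability that a typical edge is put into $R_i$ does not depend on its vertices. So, given the information from Step 1, $R_1$ and $R_2$ are independent uniform partitions of their points. Step 2 exposes some of their edges one at a time, and the later steps expose nothing. Hence, given the outcome of SELECT, $R_1'$ and $R_2'$ are independent uniform configurations on $U$.

A vertex $v\in U$ is not bad and has fewer than $s$ points in edges meeting $B$. Therefore
\[
|d_{R_i'}(v)-d_i|\le\Delta+s,\qquad |f(v)-(d_1+d_2)/2|\le2\Delta+s+1 .
\]
Since $r\le k^\delta$, we have $r^C\le d_2\le d_1/r^C$ and $3\Delta+2s+1\le d_2/(320r)$. So (F1) and (F2) hold.

Suppose that $\Lambda$ has $n'$ vertices and that $F$ contains $n''$ low vertices. Then
\[
\sum_{v\in U}f(v)=\sum_{v\text{ high}}\bigl(b(v)-d_F(v)\bigr)=\Bigl(\sum_vd(v)-kn'\Bigr)-\bigl(r|F|-kn''\bigr)\equiv-k(n'-n'')\pmod r .
\]
This is $0$ by Step 4, so (F3) holds.

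By Lemma~\ref{labs}, \whp\ $R_1'\cup R_2'$ contains an $f$-factor. Add it to $F$, and apply Observation~\ref{obs} and (S2). \hfill$\Box$

\begin{remark}
For $c$ in the range considered, the subhypergraph we find contains every high vertex of the core, and all but $e^{-k^{0.1}/2}n$ of its low vertices.
\end{remark}

\section{Below the threshold}\label{slow}

In this section we take $m=\lfloor cn/r\rfloor$ edges, each a sequence of $r$ independent uniform vertices. With probability bounded away from $0$ the result is simple, and it is then distributed as $H_r(n,c)$.

\begin{lemma}\label{llow1}
Fix $\e\in(0,1)$. Let $k$ be large, $\log k\le r\le k^{0.6}$, and $c=k+x$ with $x=(1-\e)\sqrt{rk/\log k}$. Then \whp\ $H_r(n,c)$ has no $k$-regular subhypergraph.
\end{lemma}

\begin{proof}
We first show that \whp\ every non-empty vertex set $U$ spanning at least $k|U|/r$ edges misses at most $u_0n$ vertices, where $u_0=10x/(rk)$. Write $|U|=\sigma n=(1-u)n$.

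If $\sigma\le0.9$, the expected number of such sets of this size is at most
\[
\Bigl[\frac e\sigma\Bigl(\frac{ec\,\sigma^{r-1}}k\Bigr)^{k/r}\Bigr]^{\sigma n}\le\sigma^{\sigma n},
\]
and these bounds sum to $o(1)$. Suppose instead that $u_0\le u\le0.1$. The number of edges not inside $U$ is binomial with mean at least $0.6\,m\min\{ru,1\}$. It would have to be at most $(x+ku)n/r$, which is less than half of the mean. This has probability at most $\exp(-kun/14r)$. There are at most $\exp(un\log(e/u))$ sets $U$, and $\log(e/u)=O(\log k)$. The claim follows.

Put $y_v=d(v)-c$, $\theta=1/x$ and $L=3\sqrt{k\log k}$. The degree of a random vertex is asymptotically $\Po(c)$. The degrees in a random edge are asymptotically independent copies of $1+\Po(c)$. All exponential moments of the degrees are bounded, so \whp
\begin{gather*}
\sum_vy_v^2=(c+o(1))n,\qquad\sum_v(-y_v-L)_+\le n/k,\\
\log\Bigl(\frac1m\sum_ee^{\theta y(e)}\Bigr)=r\bigl(\theta+c(e^\theta-1-\theta)\bigr)+o(1)=(1+o_k(1))\frac{rk}{2x^2}.
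\end{gather*}

Suppose that there is a $k$-regular subhypergraph, with vertex set $U$, and let $F$ be the set of all other edges. By the first part, $|F|=(1+O(1/r))xn/r$. Also $\sum_{v\notin U}y_v\ge-(u_0L+1/k)n=-o_k(1)n$, because $u_0L\le30/\sqrt r$. Since $\sum_vy_v=o(n)$,
\[
\sum_{e\in F}y(e)=\sum_vy_v(y_v+x)+k\sum_{v\notin U}y_v\ge(1-o_k(1))kn .
\]
By Jensen's inequality,
\[
(1-o_k(1))\frac{rk}{x^2}\le\frac\theta{|F|}\sum_{e\in F}y(e)\le\log\frac m{|F|}+(1+o_k(1))\frac{rk}{2x^2}.
\]
As $x\ge(1-\e)\sqrt k$, we have $\log(m/|F|)\le(\frac12+o_k(1))\log k$. So $rk/x^2\le(1+o_k(1))\log k$, contrary to the choice of $x$.
\end{proof}

{\bf Proof of Theorem~\ref{mt2}(b).} If $c<c_{r,k}$, then the core is \whp\ empty. If $r<\log k$, then $c_{r,k}$ is the larger of the two terms, by Lemma~\ref{lmu}(b). In the remaining case use Lemma~\ref{llow1} and monotonicity. \hfill$\Box$

\medskip
For larger $r$ a direct first moment bound, in the spirit of~\cite{BKV}, is enough.

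\begin{lemma}\label{llow2}
Let $r$ be large, $2\le k\le r^{5/3}$ and $c=k+r^{0.9}$. Then $c>c_{r,k}$, and \whp\ $H_r(n,c)$ has no $k$-regular subhypergraph.
\end{lemma}

\begin{proof}
For $\mu=k+r^{0.85}$, Chernoff's bound gives $1-\psi_{k-1}(\mu)\le r^{-4}$. So $c_{r,k}\le\mu+1<c$.

Let $j=\sigma n$ and $t=kj/r$. By Stirling's formula and $e/\sqrt{2\pi k}<0.8$, the expected number of $k$-regular subhypergraphs with $j$ vertices is
\[
\binom nj\binom mt\frac{(kj)!}{k!^{\,j}\,n^{kj}}\le e\sqrt{kj}\,\binom mt\bigl(0.8\,\sigma^{k/2}\bigr)^j .
\]
We claim that $\binom mt\le(1.1\,\sigma^{-k/4})^j$. If $\sigma\le\frac12$, this follows from $\binom mt\le(em/t)^t\le(r/\sigma)^{kj/r}$. If $\sigma>\frac12$, then $em/(m-t)\le r$, and so
\[
\log\binom mt\le(m-t)\log r\le\frac{2j\log r}r\Bigl(r^{0.9}+k\log\frac1\sigma\Bigr),
\]
which also gives the claim. Finally, $\sum_{j\le n}e\sqrt{kj}\,(0.9\,(j/n)^{k/4})^j=o(1)$.
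\end{proof}

{\bf Proof of Theorem~\ref{mt1}.} In (a), $k$ is large and $\sqrt{rk/\log k}\le\sqrt{k\log k}/(1+\e)$. Apply Theorem~\ref{mt2}(a) with $\e/2$. By Lemma~\ref{lmu}(b), the maximum there is $c_{r,k}$.

In (b), $r$ is large. If $r\ge k^{0.6}$, use Lemma~\ref{llow2}. Otherwise $k$ is large too, and we use Lemma~\ref{llow1} with $\e/2$. We must check that $(1-\e/2)\sqrt{rk/\log k}$ exceeds the upper bound in Lemma~\ref{lmu}(b). If $r\le(\log k)^3$, this holds because $\log(kr^2)=(1+o_k(1))\log k$ and $r\ge(\log k)^2/(1-\e)^2$. If $r>(\log k)^3$, it holds because $\log(kr^2)\le3\log k$. \hfill$\Box$

\section{Proof of Lemma~\ref{lcore}}\label{score}

We return to the setting of Section~\ref{sfind}. To \emph{explore} the cluster of a point, we expose its edge by drawing $r-1$ partners, one at a time, uniformly from the unused points. We then do the same from every unused point at a low vertex that has been reached.

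\medskip\noindent\emph{Part (a).}
For a high vertex $v$, let $\ell_v$ be the largest value of $\ell(p)$ among its candidates, and put $z(v)=d(v)\,r(k\ell_v+1)$. This bounds the total number of points in the clusters of its candidates.

In the branching process, the values $\ell(p)$ at the points of a high root are independent. Put $M=(r-1)(k-1)$. Since $Mq<1$, each $\ell(p)$ is dominated by the total size of a Galton--Watson tree with offspring distribution $\Bin(M,1/M)$. That size equals $t$ with probability $\frac1t\pr(\Bin(Mt,1/M)=t-1)=O(t^{-3/2})$. Hence $\pr(\ell(p)\ge t)=O(t^{-1/2})$, with an absolute constant.

If $\ell_v\ge t$, then at least $21$ points of $v$ have $\ell(p)\ge t$. Given $d(v)$, this has probability $O(d(v)^{21}t^{-21/2})$. It follows that $\E z(v)^8\le k^{O(1)}$ in the branching process.

In $\Lambda$ itself, the exploration of a cluster is dominated by a strictly subcritical process until a small positive proportion of the points has been used. So $\ell(p)$ has an exponential tail, with constants that depend on $r,k,c$ but not on $n$. Hence $\E\sum_vz(v)^9$ is at most a constant times $n$. This gives the uniform integrability needed to apply (S3) to $z^8$. We conclude that \whp
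\[
\sum_{v\text{ high}}z(v)^8\le k^{O(1)}n,\qquad\text{and also}\qquad\sum_vd(v)^8\le k^{O(1)}n .
\]
Part (a) follows from H\"older's inequality.

\medskip\noindent\emph{Part (b).}
Fix a set $X$ of $j=\sigma n$ high vertices, with $\sigma\le3e^{-k^{0.1}}$. At each vertex of $X$, designate all but $20$ of its points. By the degree bound in (a) and the inequality of the means, there are at most $\prod_{v\in X}d(v)^{20}\le(k^{O(1)}\sigma^{-1/8})^{20j}$ ways to do this.

Explore the clusters of the designated points in turn, stopping once $T=k^{O(1)}\sigma^{7/8}n$ points have been used. We take the constant from (a). Call a draw a \emph{collision} if it gives a point at a vertex of $X$ or at a vertex already reached.

Suppose that (a) holds and that the designated points are the candidates. Then the exploration is completed. If a candidate $p$ is not $X$-clean, one of three things happens:
\begin{itemize}
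\item $p$ is itself drawn, which is a collision;
\item a collision occurs while the cluster of $p$ is explored;
\item a vertex first reached in that cluster is drawn again later, which is a collision.
\end{itemize}
Each collision accounts for at most one candidate in each of these ways. So a violation of (b) requires at least $h=sj/12$ collisions.

At any time, at most $T+j$ vertices are in $X$ or have been reached. By the degree bound they have at most $k^{O(1)}\sigma^{49/64}n$ points. So each draw is a collision with conditional probability at most $k^{O(1)}\sigma^{49/64}$. The probability of $h$ collisions is therefore at most
\[
\Bigl(\frac{eT\,k^{O(1)}\sigma^{49/64}}h\Bigr)^h\le\bigl(k^{O(1)}\sigma^{41/64}\bigr)^h\le\sigma^{sj/24}.
\]
Multiplying by the number of choices of $X$ and of the designated points gives at most $\sigma^j$, as $s$ is large. These bounds sum to $o(1)$ over $j$.

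\medskip\noindent\emph{Part (c).}
By (S3) there are \whp\ $(\pi_k(\mu)(1-q)^{k(r-1)}+o(1))n$ isolated low vertices. Lemma~\ref{lmu}(a) gives $(1-q)^{k(r-1)}\ge\frac14$. By~\eqref{epois} and~\eqref{ex}, $\pi_k(\mu)\ge e^{-k^{2\delta}/2}/(3\sqrt k)$. \hfill$\Box$

\section{Proof of Lemma~\ref{labs}}\label{sabs}

Put $N=|U|$. In this section $o(\cdot)$ and ``\whp'' refer to $N\to\infty$. It suffices to show that every sequence of instances has a subsequence along which the conclusion holds \whp

\subsection{A fractional solution}

We first use $R_2$ to meet the demands in expectation. The route from expansion to fractional solutions through duality follows Devlin and Kahn~\cite{DK}. The treatment of the largest coordinates below is that of Berinde, Gilbert, Indyk, Karloff and Strauss~\cite{BGIKS}. We write $\|\cdot\|$ for the $\ell^1$ norm.

\begin{lemma}\label{ll1}
W.h.p.\ every $y\in\mathbb R^U$ satisfies $\sum_{e\in R_2}|y(e)|\ge d_2\|y\|/(160r)$.
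\end{lemma}

\begin{proof}
Write $d=d_2$, $\beta=1/(640r)$ and $\kappa=(\beta/100r)^2$. For $X\subseteq U$, let $\mathrm{ex}(X)$ be the number of points of $X$ minus the number of edges meeting $X$. We claim that \whp:
\begin{itemize}
\item[(P1)] $\mathrm{ex}(X)\le\beta d|X|$ whenever $|X|\le2\kappa N$;
\item[(P2)] $\displaystyle\sum_e|y(e)|\ge\frac{d\|y\|}{6r}-\frac{\kappa dN}{100r}\|y\|_\infty$ for all $y$.
\end{itemize}

For (P1), expose the edges through a set $X$ of size $j$. Then $\mathrm{ex}(X)$ is the number of draws that land in $X$. There are at most $2rdj$ draws, and each lands in $X$ with probability at most $8j/N$. So $X$ violates (P1) with probability at most $(16erj/\beta N)^{\beta dj}\le(j/N)^{3j}$. A union bound gives (P1).

For (P2), first fix $y\in[-1,1]^U$. Let $Y_1,\ldots,Y_r$ be its values at independent uniform points, and let $\Sigma$ be their sum. By Jensen's inequality, $\E|\Sigma|\ge r|\E Y_1|$ and $\E|\Sigma-\E\Sigma|\ge\E|Y_1-\E Y_1|$. So $\E|Y_1|\le3\E|\Sigma|$, and $\sum_e|y(e)|$ has mean at least $d\|y\|/6r-o(N)$.

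Exchanging two points changes this sum by at most $4$. By Azuma's inequality for random permutations, it falls more than $\kappa dN/400r$ below its mean with probability at most $\exp(-\Omega(\kappa^2dN/r^2))$. The cube has a grid of spacing at most $\kappa/1000r$ with $\exp(O(N\log r))$ elements. Since $d\ge r^C$, the bound holds \whp\ on the whole grid. Rounding to the grid and scaling gives (P2).

Now take any $y$. List the vertices in decreasing order of $|y_v|$, and cut the list into blocks $X_0,X_1,\ldots$ of size $j=\lfloor\kappa N\rfloor$, the last possibly shorter. Let $y^0$ be $y$ restricted to $X_0$, so that $\|y-y^0\|_\infty\le\|y\|/j$.

If $\|y^0\|\le\|y\|/40r$, apply (P2) to $y-y^0$. This gives
\[
\sum_e|y(e)|\ge\frac{d\|y-y^0\|}{6r}-\frac{d\|y\|}{99r}-2d\|y^0\|\ge\frac{d\|y\|}{10r}.
\]

Suppose instead that $\|y^0\|>\|y\|/40r$. In each edge meeting $X_0$, call the earliest point the \emph{leader}. For $i\le j$, (P1) shows that the first $i$ vertices have at most $\beta di$ points that are not leaders. By partial summation, $|y|$ sums to at most $\beta d\|y^0\|$ over the non-leaders in $X_0$.

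For $i\ge1$, (P1) applied to $X_0\cup X_i$ shows that at most $2\beta dj$ points of $X_i$ lie in edges meeting $X_0$. At each of them, $|y|$ is at most its average over $X_{i-1}$. So $|y|$ sums to at most $2\beta d\|y\|$ over all these points. The triangle inequality in each edge meeting $X_0$ now gives
\[
\sum_e|y(e)|\ge\frac d2\|y^0\|-2\beta d\|y^0\|-2\beta d\|y\|\ge\frac{d\|y\|}{160r}.\qedhere
\]
\end{proof}

Fix an $R_2$ satisfying Lemma~\ref{ll1}. Write $d_v=d_{R_1}(v)$, and let $m_e(v)$ be the number of points of $v$ in $e$. The vectors $\sum_{e\in R_2}z_em_e$ with all $|z_e|\le\frac12$ form a compact convex set with support function $\frac12\sum_e|y(e)|$. By Lemma~\ref{ll1}, this set contains every vector of $\ell^\infty$ norm at most $d_2/320r$. By (F2), there are therefore weights $w_e=\frac12+z_e\in[0,1]$ with
\begin{equation}\label{efrac}
f(v)-\sum_{e\in R_2}w_em_e(v)=\frac{d_v}2\qquad\text{for all }v\in U .
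\end{equation}

\subsection{The second moment}

Let $D$ be the number of points of $R_1$. We define a random set $S$ of these points, independently of how $R_1$ partitions them. Choose independent Bernoulli variables $\omega_e$ with means $w_e$, for $e\in R_2$, and put
\[
h_v=f(v)-\sum_e\omega_em_e(v),\qquad a_v=2h_v-d_v=-2\sum_e(\omega_e-w_e)m_e(v).
\]
Then $|a_v|\le\xi d_v$, where $\xi=8d_2/d_1$. In particular $0\le h_v\le d_v$. Let $S$ contain a uniformly random set of $h_v$ points of $v$, independently for each $v$.

If some possible $S$ is a union of edges of $R_1$, then those edges and the edges with $\omega_e=1$ form an $f$-factor. By (F3), $r$ divides $|S|$. So $S$ is a union of edges with probability $P(S)=\binom{D/r}{|S|/r}/\binom D{|S|}$. Define
\[
L=L(R_1)=\E_S\bigl[\mathbf 1_{S\text{ is a union of edges}}/P(S)\bigr].
\]
Then $\E L=1$, and we must show that $L>0$ \whp

Put $\chi_i=1$ for $i\in S$ and $\chi_i=-1$ otherwise. The purpose of~\eqref{efrac} is that $\E\chi_i=0$ exactly, for every point $i$. A \emph{link} is an ordered pair $(i,j)$ of distinct points whose vertices are equal or lie in a common edge of $R_2$. Each point is in a bounded number of links. The values of $\chi$ on two disjoint sets of points with no link between them are independent.

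Let $C_{ij}=\E\chi_i\chi_j$ for a link $(i,j)$. Given $\omega$, the mean of $\chi_i\chi_j$ is $(a_v^2-d_v)/(d_v(d_v-1))$ if both points are at $v$, and $a_ua_v/(d_ud_v)$ if they are at $u\ne v$. So $|C_{ij}|\le\frac12$. Pass to a subsequence along which the measure that puts mass $(r-1)/D$ at $C_{ij}$, for each link, converges weakly to a measure $\nu$. Put $\gamma=\int t^2\,d\nu(t)$.

\begin{lemma}\label{lsec}
We have $\gamma\le\frac12$ and $\E L^2\to(1-\gamma)^{-1/2}$.
\end{lemma}

\begin{proof}
Let $S',\chi',\omega',h',a'$ be an independent copy of these variables. Put
\[
A=\sum_i\chi_i,\qquad A'=\sum_i\chi_i',\qquad Z=\sum_i\chi_i\chi_i',\qquad T=Z-AA'/D .
\]
Let $\rho$ be the empirical distribution of $(\chi_i,\chi_i')$ on $\{\pm1\}^2$. Let $I$ be its mutual information, and let $K\ge I$ be its relative entropy with respect to the uniform distribution.

We have $\E L^2=\E Q$, where $Q$ is the probability that $S$ and $S'$ are both unions of edges, divided by $P(S)P(S')$. This probability is $0$ unless $r$ divides $|S\cap S'|$. In that case it is the ratio of multinomial coefficients $\binom{D/r}{\rho D/r}/\binom D{\rho D}$. By Stirling's formula, we always have $Q\le D^{O(1)}e^{(1-1/r)DI}$. When all entries of $\rho$ are at least $\frac18$, we have uniformly
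\begin{equation}\label{eQ}
Q=(1+o(1))\,\mathbf 1_{r\text{ divides }|S\cap S'|}\,\sqrt r\,e^{(1-1/r)DI}.
\end{equation}
Put $\zeta=\xi^2+d_1^{-1/2}$ and $\tau=\sqrt{6r\zeta}$. By taking $C$ large we can make $r^2\tau$ smaller than any given absolute constant.

\medskip\noindent\emph{Large deviations.}
We have $\binom{d_v}{h_v}\ge2^{d_v}e^{-\xi^2d_v}/(d_v+1)\ge2^{d_v}e^{-\zeta d_v}$. So each value of $S$ has probability at most $2^{-D}e^{\zeta D}$, and each value of $\rho$ has probability at most $e^{(2\zeta-K)D}$. The event $K\ge3r\zeta$ therefore contributes at most $D^{O(1)}e^{-\zeta D}=o(1)$ to $\E Q$.

\medskip\noindent\emph{Small deviations.}
If $K<3r\zeta$, then by Pinsker's inequality $\rho$ is within $\tau$ of uniform in the $\ell^1$ norm. Then $|T|\le2\tau D$. The entries of $\rho$ differ from those of the product of its marginals by $\pm T/4D$, so Taylor's theorem gives
\begin{equation}\label{eI}
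DI=(1+O(\tau))\,T^2/2D .
\end{equation}
The error factor tends to $1$ as $\rho$ tends to the uniform distribution.

Given $\omega$ and $\omega'$, the variable $|S\cap S'|$ is a sum of independent hypergeometric variables. Each of these is distributed as a sum of independent Bernoulli variables~\cite{VM}. The total variance is
\[
V=\sum_v\frac{h_v(d_v-h_v)h_v'(d_v-h_v')}{d_v^2(d_v-1)}=(1+O(\tau))\frac D{16}.
\]
Also $T-\E[T\mid\omega,\omega']$ is $4$ times the deviation of $|S\cap S'|$ from its conditional mean. So its conditional moment generating function at $\theta$ is at most $\exp(V(e^{4|\theta|}-1-4|\theta|))$.

Next,
\[
\E[T\mid\omega,\omega']=\sum_va_v\Bigl(\frac{a_v'}{d_v}-\frac{A'}D\Bigr).
\]
Given $\omega'$, this is a linear combination of the at most $D$ variables $\omega_e-w_e$, with coefficients at most $4r\xi$ in absolute value. By Hoeffding's lemma, its moment generating function is at most $\exp(2r^2\xi^2\theta^2D)$. Together these bounds give $\E e^{\theta T}\le\exp((1+O(\tau))\theta^2D/2)$ for $|\theta|\le2\tau$. Hence
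\begin{equation}\label{etail}
\pr(|T|\ge t)\le2\exp\bigl(-(1-O(\tau))\,t^2/2D\bigr)\qquad\text{for }0\le t\le2\tau D .
\end{equation}
Since $\tau$ is much smaller than $1/r$, it follows from \eqref{eQ}--\eqref{etail} that $Q\mathbf 1_{K<3r\zeta}$ is uniformly integrable.

\medskip\noindent\emph{The limit.}
The variable $Z$ is a sum of bounded variables of mean zero, with a dependency graph of bounded degree. Its variance divided by $D$ tends to $v_0=1+\gamma/(r-1)$. By the central limit theorem for such sums~\cite{BR}, $Z/\sqrt D$ converges in distribution to $N(0,v_0)$. Also $A$ and $A'$ have variance of order at most $D$. So $(T-Z)/\sqrt D$ and $DI-Z^2/2D$ tend to $0$ in probability. Now~\eqref{etail} gives $v_0\le1+O(\tau)$, and hence $\gamma\le\frac12$.

Given $\omega$ and $\omega'$, the characteristic function of $|S\cap S'|$ at $\theta$ has modulus at most $e^{-V(1-\cos\theta)}$. Take $\theta=2\pi j/r+4t/\sqrt D$, with $0<j<r$ and $t$ fixed. This shows that the residue of $|S\cap S'|$ modulo $r$ is asymptotically uniform and independent of $Z/\sqrt D$. By~\eqref{eQ},
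\[
\E Q\to\frac{\sqrt r}r\Bigl(1-\Bigl(1-\frac1r\Bigr)v_0\Bigr)^{-1/2}=(1-\gamma)^{-1/2}.\qedhere
\]
\end{proof}

\subsection{Short cycles}

We finish with the small subgraph conditioning method of Robinson and Wormald~\cite{RW}, in the manner of Janson~\cite{Jan}. Our cycles carry real weights, so we give the argument. Implicit constants may now depend on all fixed parameters.

An \emph{$\ell$-cycle} is a cyclic sequence of links $(i_1,j_1),\ldots,(i_\ell,j_\ell)$ on $2\ell$ distinct points, taken up to rotation and reversal, in which the pairs $\{j_a,i_{a+1}\}$ lie in $\ell$ distinct edges of $R_1$. Its \emph{weight} is $\prod_aC_{i_aj_a}\in[-\frac12,\frac12]$.

Fix $g$, and let $\Xi$ be the multiset of weights of all cycles of length at most $g$. Let $\nu_\ell$ be the image of the product measure $\nu^{\ell}$ under multiplication, and put $\Theta_g=\sum_{\ell\le g}\nu_\ell/2\ell$. The \emph{planted} law of $R_1$ is the law with density $L$. It is obtained by choosing $S$, and then partitioning $S$ and its complement uniformly.

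\begin{lemma}\label{lcyc}
Under the uniform law, $\Xi$ converges in distribution to a Poisson process of intensity $\Theta_g$. Under the planted law, it converges to a Poisson process of intensity $(1+t)\,d\Theta_g(t)$.
\end{lemma}

\begin{proof}
We compute factorial moments. Consider a tuple of distinct cycles that use $p$ points in all. Suppose that links group these points into $p_1$ connected classes, and that the points lie in $p_2$ edges. There are $O(D^{p_1})$ ways to choose the points. Under either law, they lie in edges in the prescribed pattern with probability $O(D^{p_2-p})$.

Each class and each edge contains at least two of the points. So the contribution is $o(1)$ unless each contains exactly two. In that case the cycles are disjoint, and the values of $\chi$ on different links are independent.

Under the uniform law, each required pair then contributes a factor $(1+o(1))(r-1)/D$. This gives the factorial moments of a Poisson process of intensity $\Theta_g$. Under the planted law, $|S|/D$ lies in $[\frac13,\frac23]$ and tends to $\frac12$ in probability. So a pair $\{j,i\}$ contributes a further factor $1+\chi_j\chi_i+o(1)$. Since the $\chi_i$ have mean zero, each cycle satisfies
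\[
\E\prod_a\bigl(1+\chi_{j_a}\chi_{i_{a+1}}\bigr)=1+\prod_aC_{i_aj_a}.
\]
This gives the second intensity.
\end{proof}

The density of the second Poisson process with respect to the first is
\[
W_g(\Xi)=e^{-\int t\,d\Theta_g}\prod_{t\in\Xi}(1+t).
\]
We have $\int t^2\,d\Theta_g=\sum_{\ell\le g}\gamma^\ell/2\ell$. So, for the first process,
\[
\E W_g^2=\exp\int t^2\,d\Theta_g\to(1-\gamma)^{-1/2}\quad\text{as }g\to\infty,\qquad
\E W_g^{-1}=\exp\int\frac{t^2}{1+t}\,d\Theta_g\le\frac1{1-\gamma}\le2 .
\]
Put $\e_g=(1-\gamma)^{-1/2}-\E W_g^2$, and let $\phi=\min\{W_g(\Xi),M\}$. This is a bounded continuous function of $\Xi$, and $\E[L\phi]$ is its mean under the planted law. By Lemmas~\ref{lsec} and~\ref{lcyc},
\[
\lim_{M\to\infty}\lim_{N\to\infty}\E(L-\phi)^2=(1-\gamma)^{-1/2}-2\E W_g^2+\E W_g^2=\e_g .
\]
For any $t>0$ we have $\pr(L=0)\le\pr(\phi\le t)+\E(L-\phi)^2/t^2$. Therefore
\[
\limsup_{N\to\infty}\pr(L=0)\le2t+\e_g/t^2 .
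\]
Let $g\to\infty$ and then $t\to0$. This shows that $L>0$ \whp, and completes the proof of Lemma~\ref{labs}. \hfill$\Box$

\end{document}
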